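\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathptmx}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dn}{\downarrow}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\me}{\mathrel{{-}{=}}}

\begin{document}

\title{Fixed-point automata and the finiteness problem\\ for automaton groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An invertible finite automaton generates a group of permutations of words.
Grigorchuk, Nekrashevych and Sushchanskii asked for an algorithm that decides
whether this group is finite. We prove that there is no such algorithm. The
problem stays undecidable for reset automata, as Delacourt and Ollinger
conjectured, and also for automata over a three-letter alphabet.

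The proof adapts the fixed-point tile sets of Durand, Romashchenko and Shen. A
tile set may reject a malformed configuration, whereas a group element has to act
on it. We therefore build a reversible self-simulation that works with
uninitialized memory and is exact on every input. It has two further
applications. The automorphism group of a full shift contains every proper
subgroup of $\mathbb{Q}$, which answers a question of Boyle, Lind and Rudolph. It
also contains the Grigorchuk group.
\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{automaton} consists of a finite alphabet $A$, a finite set of states, and
a table that assigns an output letter and a next state to each pair (state,
letter). Started in some state, it reads a word from left to right and prints a
word of the same length. The automaton is \emph{invertible} if in every state the
map from input letters to output letters is a permutation of $A$. Each state then
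defines a permutation of $A^*$, and these permutations generate the \emph{group of
the automaton}. In a \emph{reset} automaton the next state depends only on the
letter just read.

The \emph{finiteness problem} asks whether the group of a given invertible
automaton is finite. The question of its decidability was raised
in~\cite[Problem~7.2.1]{gns}. Our main result answers it.

\begin{thm}\label{main}
The finiteness problem for automaton groups is undecidable. It is undecidable in
the class of invertible reset automata, and also in the class of invertible
automata over a three-letter alphabet.
\end{thm}

Several neighboring problems are known to be undecidable. Gillibert~\cite{gil14}
proved this for the finiteness of automaton \emph{semigroups}. His automata
destroy incorrect data by means of a spreading error symbol, so they are not
invertible. Gillibert~\cite{gil18} and Bartholdi and Mitrofanov~\cite{bm} showed
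that one cannot decide whether a given \emph{element} of an automaton group has
finite order; there the ambient group is infinite in any case. On the positive
side, finiteness is decidable for bounded automata~\cite{bw}.

The closest work is that of Delacourt and Ollinger~\cite{do}. They translated the
finiteness problem for reset automata into the periodicity problem for permutive
one-way cellular automata, and conjectured that it is undecidable. For reversible
cellular automata that may send information both ways, periodicity had been proved
undecidable by Kari and Ollinger~\cite{ko}.

We use the idea of Durand, Romashchenko and Shen~\cite{drs}, which has its roots
in the work of G\'acs~\cite{gacs}. A system simulates another system of the same
kind at a larger scale, and Kleene's fixed-point construction makes the hierarchy
of simulations infinite. With growing zoom factors, level $k$ has time to run a
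given Turing machine for $k$ steps and can end the hierarchy if that machine
halts. (See~\cite{cgpv} for a recent general treatment.) Reversible versions of
this construction were developed by Guillon and Zinoviadis for \emph{partial}
cellular automata~\cite{zin}. Hierarchies of simulations also appear in Hochman's
automorphisms of specially built subshifts~\cite{hochman}. In those settings bad
configurations are simply excluded. We cannot exclude anything, and this leads to
two difficulties:

\begin{itemize}
\item Information moves only to the right and can never be erased. In particular,
we cannot initialize memory, or record that an error has occurred.
\item The simulation has to be controlled on all inputs, including those with
broken blocks and arbitrary contents in the work areas. A single family of
malformed words could make the group infinite.
\end{itemize}

We overcome both by writing operations as commutators that cancel exactly when
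something is wrong. The elementary tools come from reversible computing:
uncomputation~\cite{bennett}, and the use of registers with unknown
contents~\cite{boc,barenco}.

\medskip

Here is the plan of the paper.

\begin{itemize}
\item Section~\ref{causal} relates automaton groups to one-way cellular automata.
\item Section~\ref{fixed} contains the simulation and the fixed-point theorem.
\item Section~\ref{finiteness} proves Theorem~\ref{main}. It also shows that one
cannot decide whether an automaton group is torsion, or whether it is contracting.
\item Section~\ref{roots} deals with two questions of Boyle, Lind and
Rudolph~\cite[Section~3]{blr}. Can the automorphism group of a mixing shift of
finite type contain $\Z[1/p]$? Can an automorphism of infinite order have roots of
infinitely many degrees? Both answers are positive.
\item Section~\ref{grig} embeds the Grigorchuk group in the automorphism group of
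a full shift. To our knowledge, no infinite finitely generated torsion subgroup
and no subgroup of intermediate growth was known there;
see~\cite{kr,salo,cs} for earlier constructions of subgroups.
\end{itemize}

Sections~\ref{roots} and~\ref{grig} are independent of each other and are not
needed for Theorem~\ref{main}.

\section{Causal maps and cellular automata}\label{causal}

A permutation $g$ of $A^*$ is \emph{causal} if it preserves lengths and the prefix
relation. It has \emph{memory} $r$ if $g(uv)$ and $g(v)$ end with the same letter
whenever $|v|>r$. Memories add up under composition. So the causal maps $g$ such
that both $g$ and $g^{-1}$ have finite memory form a group; we call them
\emph{local}.

A local map $g$ with memory $r\ge1$ defines a cellular automaton $\hat g$ on
$A^{\Z}$:
$$
\hat g(y)_i=\text{the last letter of } g(y_{i-r}\ldots y_i).
$$
The map $g\mapsto\hat g$ is a homomorphism. Hence $\hat g$ is an
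\emph{automorphism of the full shift}, that is, a homeomorphism commuting with the
shift. Both $\hat g$ and its inverse look only to the left, so $\hat g$ is also an
automorphism of the \emph{one-sided} full shift, whose points we write as
left-infinite sequences.

The same local rule defines an automaton $\mathcal{A}(g)$. Its states are the
words of length $r$. In state $u$, on reading a letter $b$, it prints the last
letter of $g(ub)$ and moves to the state formed by the last $r$ letters of $ub$.
It is invertible because $g$ is causal, and for $r=1$ it is a reset automaton. The
next observation is essentially that of~\cite{do}.

\begin{lem}\label{automaton}
Let $g$ be a local map. If $\hat g$ has finite order, the group of
$\mathcal{A}(g)$ is finite. If $\hat g$ has infinite order, then a product of $n$
states never equals a product of $n'\ne n$ states, so the group is infinite.
\end{lem}

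\begin{proof}
Apply a product of $n$ states to a word. By induction on $n$, in every place after
the first $rn$ the result is given by the local rule of $\hat g^{\,n}$. So if
products of $n$ and of $n'$ states coincide, then $\hat g^{\,n}=\hat g^{\,n'}$.
This proves the second claim.

Suppose that $\hat g^{\,n}=\id$ with $n\ge1$. Then all products of $n$ states lie
in the finite group $K$ of causal maps that change only the first $rn$ letters.
Any product of states is an element of $K$ times a product of fewer than $n$
states. Thus the states generate a finite monoid of permutations, and such a
monoid is a group.
\end{proof}

\section{Fixed-point machines}\label{fixed}

Fix a prime $q$ and let $D=\Z/q\Z$. Elements of $D$ are \emph{digits}. For
Theorem~\ref{main} the reader may take $q=2$. We write $y\pe z$ for the operation
that adds $z$ to $y$. Lists of operations are executed from left to right; a
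product of maps is, as usual, applied from right to left.

\medskip
\textbf{Example 1} (negative). Suppose that three consecutive cells hold $x,y,z$
and we want to add $x$ to $z$. A wire in a tiling would copy $x$ into the middle
cell. This erases $y$, so it is not available to us.

\medskip
\textbf{Example 2} (positive). The list $z\me y$, \ $y\pe x$, \ $z\pe y$, \
$y\me x$ adds $x$ to $z$ and restores $y$, whatever $y$ was. Moreover, if the first
cell is missing and the two operations that involve it are skipped, the list does
nothing at all. We will use both properties.

\subsection{Tapes, programs and clocks}

Fix a \emph{period} $N\ge2$. A \emph{cell} holds a \emph{position} $p\in\Z/N\Z$, a
\emph{main digit} $x$ and a \emph{helper digit} $h$. A \emph{tape} is a nonempty
finite sequence of cells whose positions increase by $1$ modulo $N$. An
\emph{instruction} for a cell has one of the forms
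$$
x\pe c,\qquad h\pe c,\qquad x\pe c\,h^-,\qquad h\pe h^-\varphi(x),
$$
where $c\in D$, $\varphi\colon D\to D$, and $h^-$ is the helper digit of the left
neighbor. The instruction is \emph{idle} if $c=0$ or $\varphi=0$. Let $J$ be the
number of non-idle instructions; it depends only on $q$.

A \emph{layer} assigns an instruction to every position, subject to one rule:
\begin{equation}\label{rule}
\text{if position $p$ has a non-idle instruction involving $h^-$, then position
$p-1$ is idle.}
\end{equation}
A layer acts on a tape by letting every cell \emph{except the first one} execute
the instruction of its position. A layer changes none of the digits that occur on
the right-hand sides of its non-idle instructions, so reversing all signs gives
the inverse layer. A \emph{program} is a finite list of layers.

A cellular automaton applies the same rule at each step. To make it run a program,
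we give every cell a clock.

\begin{definition}
A \emph{machine} with parameters $(N,n)$ consists of a layer $\Lambda_t$ for every
$t\in D^n$ and of a permutation $\gamma$ of $D^n$, given as a list of \emph{clock
gates} $t_j\pe c\prod_{i<j}\varphi_i(t_i)$.
\end{definition}

The machine acts on words whose letters are tuples $(p,t,x,h)$, where $t\in D^n$
is the \emph{clock}. A letter is \emph{linked} to its left neighbor if it has the
same clock and the next position. Every word splits into maximal linked parts,
called \emph{runs}. A run is a pair $(t,\tau)$ of a clock value and a tape. The
machine $F$ acts on each run separately:
$$
F(t,\tau)=(\gamma(t),\Lambda_t\tau).
$$
It neither creates nor destroys links. We record three properties.

\begin{itemize}
\item $F$ is causal, and both $F$ and $F^{-1}$ have memory $1$.
\item If a local map $g$ acts on each run separately and $\hat g=\id$, then
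$g=\id$. Indeed, any word can be extended to the left so that its first letter is
not linked. In particular, $F$ and $\hat F$ have the same order.
\item Order the digits of a word from left to right, using the order
$t_1,\dots,t_n,x,h$ inside a letter. Then $F$ is \emph{triangular}: it keeps the
positions, and adds to each digit a quantity determined by the earlier digits and
by the positions of the current and earlier letters. The triangular maps on words
of a given length form a group whose cardinality is a power of $q$.
\end{itemize}

\subsection{Long gates}

A \emph{gate} is given by integers $\ell,j$ with $\ell+2\le j<\ell+N$ and by
functions $\varphi_i\colon D\to D$ for $\ell<i<j$. It is the operation
$$
x_j\pe\prod_{\ell<i<j}\varphi_i(x_i).
$$
We call $\ell$ its \emph{anchor}. On a tape, the gate is performed in every
segment of cells with positions $\ell,\dots,j$ (modulo $N$) that lies entirely in
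the tape and does not contain its first cell. These segments are disjoint. Nothing
else is changed; in particular, all helper digits keep their values. The inverse
of a gate is a gate.

The next lemma is the staircase circuit of~\cite{barenco}, together with a check
of what happens at the ends of the tape.

\begin{lem}\label{gate}
Every gate acts on tapes as some program of $4N$ layers.
\end{lem}

\begin{proof}
Each instruction below stands for the layer in which all other positions are idle.
Let $V_\ell$ be the instruction $h_\ell\pe1$. For $\ell<i<j$ let $V_i$ be the list
$$
h_i\me h_{i-1}\varphi_i(x_i),\qquad V_{i-1},\qquad h_i\pe h_{i-1}\varphi_i(x_i).
$$
The program is
$$
x_j\me h_{j-1},\qquad V_{j-1},\qquad x_j\pe h_{j-1},\qquad V_{j-1}^{-1},
$$
where $V_{j-1}^{-1}$ is the reversed list with opposite signs. It has $4(j-\ell)$
layers, and we pad it with idle ones. Different translates of the segment
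$\ell,\dots,j$ do not interact, so we consider one of them.

Suppose that it lies in the tape and avoids the first cell. By induction, $V_i$
adds $\prod_{\ell<i'\le i}\varphi_{i'}(x_{i'})$ to $h_i$ and changes no main digit.
So the program adds the required product to $x_j$, and its last part restores the
helper digits.

Suppose that the anchor is outside the tape or is its first cell. Then $V_\ell$
does nothing. By induction no $V_i$ does anything, since its two outer
instructions either cancel or are both skipped. The same is then true of the whole
program.

In the remaining case the cell $j$ is beyond the right end of the tape, and only
$V_{j-1}$ and its inverse are left.
\end{proof}

\subsection{Blocks and simulation}

We now store the letters of a machine with parameters $(N',n')$ on a tape. Assume
that $N'\le q^{n'}$, choose a number $m\ge1$, and let $L=2n'+m+4$ and $N=2L$. A
\emph{block} of a tape is a segment with positions $0,\dots,L-1$ or $L,\dots,2L-1$
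that does not contain the first cell. We name its main digits as follows:
$$
\begin{array}{|c|c|c|c|c|c|c|}\hline
\text{unused}& p_1\ldots p_{n'}& t_1\ldots t_{n'}& w_1\ldots w_m& s& X& H\\ \hline
\end{array}
$$
The block \emph{encodes} the letter $(p,t,X,H)$, where $p$ is the number with
digits $p_1,\dots,p_{n'}$, reduced modulo $N'$. The digits $w_i$ are the
\emph{work area} and $s$ is the \emph{guard}. The block is \emph{clean} if all
$w_i$ are zero, and \emph{dirty} otherwise.

A tape is \emph{complete} if its last position is $L-1$ or $2L-1$. Every tape is a
prefix of a complete one. A complete tape consists of an initial fragment followed
by a sequence of blocks. Cut this sequence just before each dirty block. The parts
encode words, which we call the \emph{pieces} of the tape.

Let $g$ be a causal map on such words that keeps positions. We define a
permutation $g^\dn$ of complete tapes: it replaces every piece $u$ by $g(u)$,
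rewriting only the digits $t_i$, $X$, $H$ of the blocks. The cuts stay in place,
and every nonempty word is the only piece of some tape. Therefore \emph{the map
$g\mapsto g^\dn$ is an injective homomorphism}.

To simulate a machine $F'$ means to find a program for $F'^{\dn}$. Note that we do
not try to compute in a dirty block. Such a block has to behave like the first
letter of a word: its clock moves and its other digits stay.

The \emph{selector} of $F'$ is the following function. Its input consists of the
$4n'$ position and clock digits of two adjacent letters. It has $J$ outputs, one
for each non-idle instruction. An output is $1$ if the letters are linked and the
right one has to execute this instruction, and is $0$ otherwise. A \emph{circuit}
is a list of \emph{nodes} of the form $\varphi(y)\psi(z)$, where $y$ and $z$ are
inputs or earlier nodes; the last $J$ nodes are the outputs. Constants, tests of
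input digits, and the Boolean operations AND and NOT are nodes of this form.

\begin{lem}\label{simulation}
Suppose that $F'$ has at most $m$ clock gates and that its selector is computed by
a circuit with $m$ nodes. Then some list of at most $20Jm$ gates acts on complete
tapes as $F'^{\dn}$.
\end{lem}

\begin{proof}
We first describe gates that act on a block $B$ and are anchored at the first cell
of the preceding block $B^-$. On a complete tape they are performed exactly where
both blocks exist.

Let $C$ be the list of $m$ gates whose $i$th member adds to $w_i$ the expression
for the $i$th node. It takes the inputs from $B^-$ and $B$ and the earlier nodes
from the work area of $B$. In a clean block, $C$ writes down the values of all
nodes. Let $G$ be the gate
$$
s\pe\prod_{i=1}^m[w_i=0],
$$
where the bracket is $1$ if the condition holds and $0$ otherwise.

Consider a non-idle instruction. Applied to the letter in $B$, it would add to its
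\emph{target}, $X$ or $H$, a term $c$, $cH^-$ or $H^-\varphi(X)$, where $H^-$ is
the digit $H$ of $B^-$. Let $w_o$ hold the output node for this instruction. The
operation
$$
\text{target}\pe s\cdot w_o\cdot\text{term}
$$
is a gate, since all factors come from digits to the left of the target. Let $E$
consist of $C$, this gate, and $C^{-1}$. The only effect of $E$ is to add $sy$ to
the target, where $y$ depends neither on $s$ nor on the target. Hence the only
effect of the list
$$
E^{-1},\quad G,\quad E,\quad G^{-1}
$$
is to add $y$ to the target if $B$ is clean. If $B$ is dirty, the list does
nothing. In a clean block, $y$ equals the term if the selector chooses this
instruction, and $y=0$ otherwise.

Concatenate these lists for all $J$ instructions. Do this first for the blocks with
positions $0,\dots,L-1$ and then for the other blocks. Now every letter that is
not the first one in its piece has executed the instruction prescribed by $F'$, if
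any. The order of the two passes does not matter: if a letter uses $H^-$, it is
linked to its left neighbor, which is idle by~\eqref{rule}.

Finally, apply the clock gates of $F'$ to the digits $t_i$ in both kinds of
blocks. Anchor them at the first cell of the \emph{same} block, so that they are
performed in every block. The total number of gates is at most
$2J(4m+4)+2m\le20Jm$.
\end{proof}

\textbf{Remark}. Lemmas~\ref{gate} and~\ref{simulation} give a program of at most
$80JmN$ layers. This program can be written down for any circuit with the right
numbers of inputs, nodes and outputs, whatever the circuit computes.

Its instructions can also be found one at a time. Given the number of a layer,
division by $4N$ gives the number of the gate and the step in the program of
Lemma~\ref{gate}. The list of gates consists of a bounded number of copies of $C$
and $C^{-1}$, a bounded number of single gates, and the clock gates. So a few
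arithmetic operations identify the gate and the only active position of the layer.
The function $\varphi_i$ at that position is then found by looking up at most one
node or clock gate. Apart from this lookup, the time is polynomial in $\log N$.

\subsection{Closing the hierarchy}

The program that simulates $F'$ is long, but each of its instructions is easy to
find. A machine that runs this program therefore has a simple selector. This
allows us to close the construction as in~\cite{drs}. Put
$$
n_k=10k,\qquad m_k=8^k,\qquad L_k=2n_{k+1}+m_{k+1}+4,\qquad N_k=2L_k,\qquad
R_k=2^{7k}.
$$
A machine of \emph{level} $k$ has parameters $(N_k,n_k)$. Its tapes encode words
of level $k+1$, with work areas of size $m_{k+1}$. For all large $k$ we have
\begin{equation}\label{sizes}
N_k\le q^{n_k}\qquad\text{and}\qquad 80Jm_{k+1}N_k\le R_k .
\end{equation}

Our applications differ in the way the programs are distributed over the clock
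values, so we leave this choice open.

\begin{definition}
Let $S$ be a finite set. A \emph{recipe} turns, for every large enough $k$, any
family $(P_\sigma)_{\sigma\in S}$ of programs with period $N_k$ and length $R_k$
into a family $(F_\sigma)_{\sigma\in S}$ of machines of level $k$, so that:
\begin{itemize}
\item the clock gates of $F_\sigma$ depend only on $k$ and $\sigma$, and can be
listed in time polynomial in $k$;
\item the instruction of $F_\sigma$ for a given clock value and position can be
computed in time polynomial in $k$, with an oracle for the individual instructions
of the programs.
\end{itemize}
\end{definition}

\begin{thm}\label{fixedpoint}
For every recipe there exist a number $k_0$ and, for all $k\ge k_0$ and
$\sigma\in S$, programs $P_{k,\sigma}$ and level $k$ machines $F_{k,\sigma}$ such
that

\textup{(a)} the recipe turns $(P_{k,\sigma})_\sigma$ into $(F_{k,\sigma})_\sigma$;

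\textup{(b)} $P_{k,\sigma}$ acts on complete tapes as $F_{k+1,\sigma}^\dn$.

\noindent All these objects can be computed from the recipe, given with its time
bound and its threshold for $k$.
\end{thm}

\begin{proof}
Let $z$ be the text of a Turing machine. Let $C(z,k,\sigma)$ be the tableau circuit
that takes $4n_k$ digits $y$, simulates $2^k$ steps of $z$ on the input
$(z,k,\sigma,y)$, and returns the first $J$ bits of the result. This standard
circuit (see, e.g., \cite{sipser}) is a rectangular array of copies of one small
circuit, preceded by an input row. It has at most $4^k\,\mathrm{poly}(|z|+k)$
nodes, and the node with a given number can be found in time
$\mathrm{poly}(|z|+k)$. For large $k$ we pad it to exactly $m_k$ nodes.

Apply the constructions of Lemmas~\ref{gate} and~\ref{simulation} to the circuit
$C(z,k+1,\sigma)$ and to the clock gates that the recipe prescribes for $k+1$ and
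$\sigma$. Pad the result with idle layers to length $R_k$, using~\eqref{sizes},
and call it $P(z,k,\sigma)$. By the remark above, any instruction of this program
can be found in time $\mathrm{poly}(|z|+k)$.

Now write a Turing machine $Z$ that, on input $(z,k,\sigma,y)$, evaluates at $y$
the selector of the $\sigma$th machine made by the recipe from the programs
$P(z,k,\cdot)$. (If $k$ is too small for these objects to be defined, $Z$ returns
zeros.) The machine $Z$ never runs $z$. It only looks up polynomially many nodes
of circuits built from the text $z$. So it halts in time $\mathrm{poly}(|z|+k)$.

Let $z$ be the text of $Z$ itself. Choose $k_0$ so that for all $k\ge k_0$ the
recipe is defined, \eqref{sizes} holds, the numbers of nodes and of clock gates
are at most $m_k$, and $Z$ halts within $2^k$ steps. These conditions compare
explicit polynomials and exponentials, so $k_0$ can be computed.

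Put $P_{k,\sigma}=P(z,k,\sigma)$ and define $F_{k,\sigma}$ by~(a). Then
$C(z,k+1,\sigma)$ computes the selector of $F_{k+1,\sigma}$, and
Lemmas~\ref{gate} and~\ref{simulation} give~(b).
\end{proof}

\section{The finiteness problem}\label{finiteness}

\subsection{Cyclic clocks}\label{cyclic}

The simplest recipe has one machine on each level. Let $e_k\in\{0,\dots,k\}$ be a
sequence computable in time polynomial in $k$. Put $T_k=q^{n_k}$ and regard the
clock as a number modulo $T_k$, with the least significant digit first. Let
$\gamma(t)=t+1$. This map is given by the clock gates
$$
t_j\pe\prod_{i<j}[t_i=q-1],\qquad j=n_k,\dots,2,1 .
$$
Let the list $\Lambda_0,\dots,\Lambda_{T_k-1}$ consist of $e_k$ copies of the given
program followed by idle layers. There is room for them, since $kR_k\le T_k$.

Theorem~\ref{fixedpoint} gives machines $F_k$, $k\ge k_0$, such that for every
complete tape $\tau$
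\begin{equation}\label{tower}
F_k^{T_k}(0,\tau)=\bigl(0,\,(F_{k+1}^{e_k})^\dn\,\tau\bigr).
\end{equation}

\begin{lem}\label{order}
If $e_k=0$ for some $k\ge k_0$, then $F_{k_0}$ has finite order. If no $e_k$ is
divisible by $q$, then $F_{k_0}$ has infinite order.
\end{lem}

\begin{proof}
Every run is taken to a run with clock $0$ by a power of $F_k$, and every tape is a
prefix of a complete one. So a power of $F_k$ is the identity as soon as it fixes
all runs $(0,\tau)$ with $\tau$ complete. By~\eqref{tower} and the injectivity of
$g\mapsto g^\dn$,
$$
F_k^i=\id\quad\Longleftrightarrow\quad T_k\text{ divides }i\ \text{ and }\
F_{k+1}^{\,e_ki/T_k}=\id .
$$
If $e_k=0$, then $F_k$ has finite order, and hence so do $F_{k-1},\dots,F_{k_0}$.

Suppose that no $e_k$ is divisible by $q$ and $F_{k_0}^i=\id$ for some $i>0$. The
equivalence produces an infinite sequence of positive integers, each containing a
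smaller power of $q$ than the previous one. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for reset automata]
Let $q=2$. Given a Turing machine $M$, put $e_k=0$ if $M$ halts on the empty input
within $k$ steps, and $e_k=1$ otherwise. From $M$ we can compute the machine
$F=F_{k_0}$, and with it the invertible reset automaton $\mathcal{A}(F)$. By
Lemma~\ref{order}, $F$ has finite order if and only if $M$ halts, and the same is
true of $\hat F$. By Lemma~\ref{automaton}, the group of $\mathcal{A}(F)$ is finite
if and only if $M$ halts.
\end{proof}

The same reduction applies to other properties. The \emph{section} $g|_u$ of a
causal map is defined by $g(uv)=g(u)\,g|_u(v)$. An automaton group is
\emph{contracting} if there is a finite set that contains, for each element $g$,
the sections $g|_u$ for all long enough $u$.

\begin{cor}
It is undecidable whether the group of an invertible automaton is torsion, and
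whether it is contracting.
\end{cor}

\begin{proof}
If $M$ halts, the group of $\mathcal{A}(F)$ is finite and has both properties.
Otherwise, by Lemma~\ref{automaton}, products of different numbers of states are
different. So every state has infinite order. All sections of a product of $n$
states are again products of $n$ states, so the group is not contracting.
\end{proof}

\subsection{Three letters}\label{three}

The alphabet of $F$ grows with $M$. For $q=2$, triangularity lets us replace it by
$\{0,1,\#\}$.

\begin{lem}\label{recode}
Let $q=2$ and $N\le2^n$. There is a homomorphism $g\mapsto\tilde g$ from the group
of triangular local maps with parameters $(N,n)$ to the group of local maps over
$\{0,1,\#\}$, such that the cellular automaton of $\tilde g$ is the identity only
for $g=\id$. The local rule of $\tilde g$ can be computed from that of $g$.
\end{lem}

\begin{proof}
A string of $b=2n+2$ bits encodes a letter: it lists $n$ position digits (read
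modulo $N$), the clock, $x$ and $h$. Write a given word as $u_0\#u_1\#\cdots\#u_j$
with binary strings $u_i$. Leave $u_0$ and the signs $\#$ unchanged. Cut the list
$u_1,\dots,u_j$ after every string whose length is not $b$. In each part, bring the
last string to length $b$ by ignoring its extra bits or by padding it with zeros.
Apply $g$ to the encoded word, write the new clock, main and helper digits back,
and discard the padding.

Since $g$ is triangular, the padding has no influence on the bits that are kept.
Therefore $\tilde g$ preserves prefixes and $g\mapsto\tilde g$ is a homomorphism.

Let $g$ have memory $r$. A bit can change only if it is among the first $b$ bits
after a sign $\#$. Its new value depends only on its own string and on at most $r$
immediately preceding strings, all of length $b$. So $\tilde g$ has memory
$(r+1)(b+1)$. Finally, the encoding of any word, placed after $\#\#$, is
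transformed according to $g$ whatever stands further to the left.
\end{proof}

Applying Lemma~\ref{automaton} to $\tilde F$, we get an automaton over three
letters whose group is finite if and only if $M$ halts. This completes the proof
of Theorem~\ref{main}. We have also proved the following statement.

\begin{cor}
It is undecidable whether an automorphism of the one-sided full shift on three
letters, given by its local rule, has finite order.
\end{cor}

\textbf{Remark}. In this corollary three letters are optimal, since the one-sided
full shift on two letters has only two automorphisms~\cite{hedlund}. Our argument
does not settle the finiteness problem for general automata over two letters, or
for bireversible automata.

\section{Automorphisms with many roots}\label{roots}

Equation~\eqref{tower} says that $T_k$ steps of level $k$ perform $e_k$ steps of
level $k+1$. A single step of level $k+1$ thus provides a root of degree $e_k$. We
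show that the roots provided by all levels accumulate on the ground level. Let
$\Z_{(q)}$ be the additive group of rational numbers whose denominators are not
divisible by $q$.

\begin{thm}\label{rationals}
For every prime $q$, the group $\Z_{(q)}$ embeds in the automorphism group of a
one-sided full shift. For $q=2$ three letters are enough.
\end{thm}

\begin{proof}
Take the machines of Section~\ref{cyclic} with $e_k=1$ if $q$ divides $k$, and
$e_k=k$ otherwise. On words of a given length, the order of $F_k$ is a power of
$q$. So for $\alpha\in\Z_{(q)}$ we may define $F_k^\alpha$ on these words as
$F_k^i$, where $i$ is an integer congruent to $\alpha$ modulo a large power of $q$.
The maps $F_k^\alpha$ are causal and triangular, and act on each run separately.
The homomorphism $\alpha\mapsto F_{k_0}^\alpha$ is injective by Lemma~\ref{order}.
Approximating $\beta\in\Z_{(q)}$ by integers, we get from~\eqref{tower}
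\begin{equation}\label{tower2}
F_k^{T_k\beta}(0,\tau)=\bigl(0,\,(F_{k+1}^{e_k\beta})^\dn\,\tau\bigr)
\qquad\text{for complete }\tau .
\end{equation}

It remains to prove that every $F_k^\alpha$ has finite memory. There is $j\ge0$
such that $e_ke_{k+1}\cdots e_{k+j-1}\alpha$ is an integer. We use induction on
$j$, for all $k$ at once. For $j=0$ the map $F_k^\alpha$ has memory $|\alpha|$.

Let $j>0$. It is enough to bound the memory on runs with a given clock value
$t\in\{0,\dots,T_k-1\}$. Write $\alpha+t=i+T_k\beta$ with $i\in\{0,\dots,T_k-1\}$
and $\beta\in\Z_{(q)}$. Then
$$
F_k^\alpha=F_k^{\,i}\,F_k^{T_k\beta}\,F_k^{-t}.
$$
The outer factors have finite memory, and the middle one is applied to runs with
clock $0$. The numbers $\alpha$ and $\beta$ have the same denominator. So by the
induction hypothesis $F_{k+1}^{e_k\beta}$ has some finite memory $r$.

Consider a tape $uv$ with $|v|>(r+1)L_k$. Append the same cells to $uv$ and to $v$,
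as few as possible, to make both tapes complete. By causality this does not affect
the images of the existing cells. The two complete tapes have the same last $r+1$
blocks. So their last pieces either coincide or end with the same $r+1$ letters.
By~\eqref{tower2}, the last block has the same image in both cases. Thus the middle
factor has memory $(r+1)L_k$ on runs with clock $0$, and the induction is complete.

The required embedding sends $\alpha$ to the cellular automaton of
$F_{k_0}^\alpha$. For $q=2$ we can also apply Lemma~\ref{recode}.
\end{proof}

To pass to two-sided shifts we use two known facts. Let $X$ be a two-sided mixing
shift of finite type with more than one point. Then $\mathrm{Aut}(X)$ is residually
finite~\cite{blr}, and it contains a copy of the automorphism group of every
two-sided full shift~\cite{kr}.

\begin{cor}
For such $X$, a subgroup of $\mathbb{Q}$ embeds in $\mathrm{Aut}(X)$ if and only if
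it is not $\mathbb{Q}$ itself. In particular, $\mathrm{Aut}(X)$ contains $\Z[1/p]$
for every prime $p$, and it has an element of infinite order with roots of all odd
degrees.
\end{cor}

\begin{proof}
The group $\mathbb{Q}$ is not residually finite. A nonzero proper subgroup $B$ is
not divisible, so there are a prime $q$ and an element $x\in B\setminus qB$. For
any $y\in B$ the group $\langle x,y\rangle$ is cyclic, and $x$ is its generator
multiplied by an integer prime to $q$. Hence $y/x\in\Z_{(q)}$. So $B$ embeds in
$\Z_{(q)}$, and Theorem~\ref{rationals} applies.
\end{proof}

\section{The Grigorchuk group}\label{grig}

So far the clock has been a cycle. Replacing it by another graph, we can realize a
non-abelian group. The Grigorchuk group $\Gamma$ is generated by four causal maps
of binary words: $a$ flips the first bit, and
$$
\begin{array}{lll}
b(0u)=0\,a(u),\quad & c(0u)=0\,a(u),\quad & d(0u)=0\,u,\\
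b(1u)=1\,c(u), & c(1u)=1\,d(u), & d(1u)=1\,b(u).
\end{array}
$$
It is an infinite torsion group of intermediate growth~\cite{grig}.

\begin{thm}\label{grigthm}
The group $\Gamma$ embeds in the automorphism group of the one-sided full shift on
three letters. Hence it embeds in the automorphism group of every two-sided mixing
shift of finite type with more than one point.
\end{thm}

The sets $K_1=\{1,a\}$ and $K_2=\{1,b,c,d\}$ are groups, isomorphic to $\Z/2\Z$ and
$(\Z/2\Z)^2$. Let $W=K_1*K_2$. The formulas above define sections $w|_v\in W$ for
$w\in W$, with $(w'w)|_v=w'|_{w(v)}\,w|_v$. We need three facts. The first two are
standard~\cite[Chapter~VIII]{harpe}, and the third is read off the formulas.

\begin{description}
\item{(G1)} The natural map $w\mapsto\bar w$ from $W$ to $K_1\times K_2$ factors
through $\Gamma$.

\item{(G2)} For nonempty $v$, the reduced length of $w|_v$ is at most $(|w|+1)/2$.

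\item{(G3)} List the words of length $n$ as $v_0=1^n,\ v_1,\ \dots,\
v_{2^n-1}=1^{n-1}0$, by alternately flipping the first bit and the bit after the
first zero. (This is the reflected Gray code with $0$ and $1$ exchanged, so the
index of a word is computable in polynomial time.) Then $a$ exchanges $v_{2i}$ and
$v_{2i+1}$. An element $y\in K_2$ fixes both ends of the list, and either exchanges
$v_{2i+1}$ and $v_{2i+2}$ or fixes them. All sections of generators at these words
are trivial, with two exceptions: for $y\in K_2$, the section at the first word
lies in $K_2$, and the section at the last word lies in $K_1$.
\end{description}

There is a new difficulty here. A nontrivial section occurs in a single step at an
end of the list, while its simulation takes many layers. We will make each
generator conjugate to a map that can be simulated by one layer, and spread the
conjugating programs along the list.

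\begin{proof}[Proof of Theorem~\ref{grigthm}]
Let $q=2$, so that every layer is its own inverse.

\medskip
\textbf{First step (the recipe).} A clock value of level $k$ is a pair $(f,v)$. The
\emph{flags} $f=(f_1,f_2)\in K_1\times K_2$ occupy the first three bits, and $v$ is
a word of length $n=n_k-3$. We write runs as $(f,v,\tau)$.

Let $S=\{1,2\}$. Given programs $P_1,P_2$, let $Q_0,\dots,Q_{2^{n-1}-1}$ be the
layers of $P_2$, followed by those of $P_1$ and by idle layers. For
$y\in K_1\cup K_2$, let $\Phi_y$ be the layer that adds the bits of $y$ to the main
digits in the positions where blocks keep the corresponding flags. Define layers
$$
\lambda(a,v_{2i})=\lambda(a,v_{2i+1})=Q_i,\qquad
\lambda(y,v)=\Phi_{y|_v}\quad(y\in K_2),
$$
and machines
$$
E_y(f,v,\tau)=(f,\ y(v),\ \lambda(y,v)\tau),\qquad
I_y(f,v,\tau)=(\bar yf,\ v,\ \tau).
$$
By (G3), the map $y\mapsto E_y$ is an action of each $K_j$. (At the two ends of the
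list, $y\mapsto y|_v$ is a homomorphism on $K_2$.) The maps $E_y$ commute with all
$I_{y'}$. So $G_y=E_yI_y$ extends to an action $w\mapsto G_w$ of $W$ by triangular
local maps.

The recipe outputs the two machines
$$
U_j(f,v,\tau)=E_{f_j}(f,v,\tau),\qquad j=1,2 .
$$
The clock map of $U_1$ is one gate. The clock map of $U_2$ flips the bit after the
first zero of $v$ according to a linear function of $f_2$ that depends on the place
of this zero. It takes at most two gates for each place. So this is indeed a
recipe. By construction,
\begin{equation}\label{conj}
U_j^2=\id\qquad\text{and}\qquad U_jI_yU_j=G_y\quad\text{for }y\in K_j .
\end{equation}
Apply Theorem~\ref{fixedpoint}, and add a subscript $k$ to indicate the level.

\medskip
\textbf{Second step (recovering the sections).} Fix $k$ and work with complete
tapes of level $k$. The program $P_{k,j}$ acts on them as the involution
$\pi_j=U_{k+1,j}^\dn$. The formula
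$$
\rho_y=\pi_j\,\Phi_y\,\pi_j\qquad(y\in K_j)
$$
defines an action $\rho$ of $W$. On the blocks $\Phi_y$ acts as $I_{k+1,y}^\dn$.
So by~\eqref{conj}, $\rho_w$ acts on the blocks as $G_{k+1,w}^\dn$. In the initial
fragment, $\rho_w$ only adds bits of $\bar w$ to some digits. Since
$G_{k+1,w}=\id$ implies $\bar w=1$, we have $\rho_w=\id$ if and only if
$G_{k+1,w}=\id$.

Let $\theta_{v_i}$ be the map that applies $\pi_2$ and then, in order, all layers
$Q_l$ with $2l<i$. It equals $\pi_2$ at the first word of the list and
$\pi_1\pi_2\pi_2=\pi_1$ at the last one. For every generator $y$ and every $v$,
$$
\lambda(y,v)\,\theta_v=\theta_{y(v)}\,\rho_{y|_v}.
$$
For $y=a$ this follows from the definition of $\theta$. For $y\in K_2$ it is the
definition of $\rho$ at the two ends, and elsewhere it follows from
$\theta_{v_{2i+1}}=\theta_{v_{2i+2}}$. Consequently, for all $w\in W$,
$$
G_{k,w}(f,\ v,\ \theta_v\tau)=(\bar wf,\ w(v),\ \theta_{w(v)}\,\rho_{w|_v}\tau).
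$$
Every tape is a prefix of a complete one. Therefore $G_{k,w}=\id$ if and only if
\begin{equation}\label{crit}
\bar w=1,\quad\text{and}\quad w(v)=v,\ \ G_{k+1,\,w|_v}=\id\ \text{ for all $v$ of
length }n_k-3 .
\end{equation}

\textbf{Third step (the kernel).} Suppose that $G_{k_0,w}=\id$.
Iterating~\eqref{crit}, we see that $w$ fixes all binary words. So $w$ is trivial
in $\Gamma$.

Conversely, let $w$ be trivial in $\Gamma$. We show that $G_{k,w}=\id$ for all
$k\ge k_0$, by induction on the reduced length of $w$. Length $0$ is clear, and
length $1$ does not occur. For $|w|\ge2$ the sections $w|_v$ are trivial in
$\Gamma$, and they are shorter than $w$ by~(G2). Also $\bar w=1$ by~(G1).
So~\eqref{crit} holds.

Thus the maps $G_{k_0,w}$ form a group isomorphic to $\Gamma$. It remains to apply
Lemma~\ref{recode} and, for the second assertion, the embedding theorem
of~\cite{kr}.
\end{proof}

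\end{document}
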